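# Smooth self-affine sets and smooth limit sets are algebraic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a self-affine set in $\mathbb R^n$ which is a $C^n$ submanifold near one of its points lies in an affinely homogeneous algebraic variety of the same dimension. This fails in class $C^{n-1,\alpha}$, for every $\alpha<1$ and every dimension $1\le d\le n-1$. We also characterize the algebraic sets that contain self-affine sets, answering a question of Feng and Käenmäki. The same method shows that the limit set of a Zariski dense subgroup of a semisimple Lie group, in any flag manifold, is never a proper $C^2$ submanifold. Consequently, an irreducible projective Anosov representation whose limit set is a $C^2$ manifold of positive dimension comes from a cocompact lattice in a group of rank one.

## 1. Introduction

A nonempty compact set $K\subset\mathbb R^n$ is *self-affine* if $K=\bigcup_i f_i(K)$ for finitely many invertible affine contractions $f_i$. It is *nontrivial* if it is not a point. No separation condition is assumed. Submanifolds are embedded, and Zariski closures are taken over $\mathbb R$.

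### 1.1 Self-affine sets

Self-similar sets cannot be smooth unless they are flat [Ma, BK]. Bandt and Kravchenko [BK] showed that there are many $C^1$ self-affine curves in the plane, but that the only $C^2$ ones are segments and parabolic arcs.

Call the image of $t\mapsto(t,t^2,\dots,t^k)$, $t\in\mathbb R$, $k\geq1$, under an injective affine map a *moment curve*. Feng and Käenmäki [FK] proved that an analytic curve containing a nontrivial self-affine set is an arc of a moment curve. They also proved that compact algebraic hypersurfaces contain no nontrivial self-affine sets. They called the characterization of all algebraic surfaces containing self-affine sets "the ultimate open question" of this topic. They further asked when a self-affine measure can give positive mass to an analytic curve.

To my knowledge, no finite smoothness threshold was known beyond plane curves. We determine it in all dimensions and codimensions.

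**Definition.** A *model* is a set $V=\mathcal Up\subset\mathbb R^n$, where $\mathcal U$ is a connected unipotent group of affine maps, such that $aV=V$ for some affine map $a$ that fixes $p$ and has diagonalizable linear part with eigenvalues in $(0,1)$.

In suitable affine coordinates, a model is the graph of a polynomial map (Lemma 5).

**Theorem A.** *Let $1\le d\le n-1$.*

1. *Let $K\subset\mathbb R^n$ be self-affine. Suppose that some nonempty relatively open subset of $K$ is a $d$-dimensional $C^n$ submanifold. Then $K$ lies in a $d$-dimensional model $V$, and $K$ is the closure of its interior in $V$.*
2. *For every $\alpha\in(0,1)$, some self-affine set in $\mathbb R^n$ has a nonempty relatively open subset that is a $d$-dimensional $C^{n-1,\alpha}$ submanifold, but lies in no $d$-dimensional algebraic set. For $d=1$ this set can be taken to be an arc.*

The one-dimensional models are the moment curves, so the case $n=2$ of part 1 is the rigidity theorem of [BK]. In $\mathbb R^3$ there are exactly five two-dimensional models up to affine equivalence (Section 4):
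$$z=0,\qquad z=x^2,\qquad z=x^2+y^2,\qquad z=xy,\qquad z=xy+x^3 .$$

The next theorem concerns arbitrary self-affine sets and answers the two questions from [FK] above. A *self-affine measure* is a probability measure $\mu=\sum p_i(f_i)_*\mu$ with all $p_i>0$.

**Theorem B.**

1. *The Zariski closure of a self-affine set is a model. Every model contains a self-affine set with nonempty interior in it.*
2. *A real algebraic set contains a nontrivial self-affine set if and only if it contains a moment curve.*
3. *Let $\mu$ be a self-affine measure on $K$, and let $V$ be the Zariski closure of $K$. If $N$ is a $C^\infty$ submanifold with $\mu(N)>0$, then $\dim N\ge\dim V$. If $N$ is moreover analytic, it contains a nonempty open subset of $V$.*

### 1.2 Limit sets

Limit sets of linear groups raise the same question. Many of them are $C^{1,\alpha}$ manifolds [B2, La, ZZ]. Further smoothness was known to force rigidity in the following cases.

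- Benoist [B2] proved that a divisible convex set whose boundary is $C^{1,\alpha}$ for all $\alpha<1$ is an ellipsoid.
- Potrie and Sambarino [PS] proved that a Hitchin representation with $C^\infty$ limit curve is Fuchsian.
- Edwards, Lee and Oh [ELO] showed that limit sets of Zariski dense discrete groups in the full flag manifold do not lie in smooth submanifolds of positive codimension.
- Zimmer [Z] considered irreducible projective Anosov representations $\rho$ whose limit set is a $d$-dimensional $C^2$ manifold. Assuming that $\wedge^{d+1}\rho$ is irreducible, he derived an eigenvalue identity. This excludes Zariski density in $\mathrm{PGL}_{n+1}(\mathbb R)$ for $n\ge2$.
- Canary, Oh and Zimmer [COZ] excluded $C^1$ limit sets of Zariski dense discrete groups when the limit set is "slim" and the parabolic subgroup is not maximal.

We settle the $C^2$ problem for all semisimple groups and all flag manifolds, with no discreteness, Anosov or transversality hypothesis.

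**Theorem C.** *Let $\mathsf G$ be a connected semisimple linear Lie group, $\mathsf P$ a parabolic subgroup, and $\Gamma<\mathsf G$ a Zariski dense subgroup with limit set $\Lambda\subset\mathsf G/\mathsf P$. If some nonempty relatively open subset of $\Lambda$ is a $C^2$ submanifold, then $\Lambda=\mathsf G/\mathsf P$.*

**Corollary.** *Let $\rho:\Gamma\to\mathrm{PGL}_{n+1}(\mathbb R)$ be an irreducible projective Anosov representation whose limit set is a $C^2$ submanifold of positive dimension. Then the identity component $\mathsf G$ of the Zariski closure of $\rho(\Gamma)$ is simple of real rank one. The limit set is a $\mathsf G$-orbit, and $\rho(\Gamma)\cap\mathsf G$ is a cocompact lattice in $\mathsf G$.*

### 1.3 The local theorem

Theorems A(1) and C come from one local statement. Let $S\subset\mathrm{GL}_{n+1}(\mathbb R)$ be a semigroup. Let $M\subset\mathbb{RP}^n$ be a $C^r$ submanifold of dimension $d\ge1$, with $r\ge1$, and let $p\in M$. Write $(M,x)$ for the germ of $M$ at $x$. For a neighbourhood $U$ of $p$ in $M$, put
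$$\Sigma(U)=\{s\in S:\ sp\in U,\ \ s(M,p)=(M,sp)\}.$$

**Theorem D.** *Assume that*

- *$\Sigma(M)p$ is dense in $M$;*
- *some $g\in\Sigma(M)$ fixes $p$, and its derivative on $T_pM$ has spectral radius less than $1$.*

*Then the Zariski closure $G$ of $\Sigma(U)$ is the same for all small $U$, and it is a group. Moreover, a neighbourhood of $p$ in $M$ is an open subset of the orbit $Gp$ in each of the following cases:*

*(a) $r=n$;*

*(b) $g$ is semisimple and its eigenvalues have at most $r+1$ distinct moduli;*

*(c) $r=2$, $g$ is semisimple, and $G$ is reductive.*

*In case (a), $C^n$ cannot be replaced by $C^{n-1,1}$, for any $1\le d\le n-1$.*

I do not know whether $C^{n-1,1}$ suffices in Theorem A, where the semigroup is finitely generated.

The idea of deducing homogeneity from the stabilization of the isotropy algebras of jets goes back to Cartan, Singer [Si] and Gromov [Gr]. See [BFL] for a well-known dynamical application. A dimension count forces stabilization only after about $n^2$ derivatives. Our bounds come from two observations. Zariski density forces all isotropy algebras to contain the directions expanded by $g$ (Lemma 2). The remaining directions are controlled by nilpotence (Lemma 3 and Section 2.4).

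## 2. Proof of Theorem D

The sharpness statement is proved in Section 6. We use the following standard facts about real algebraic groups and semialgebraic sets [Bo, BCR].

- A Zariski closed subsemigroup of $\mathrm{GL}_{n+1}(\mathbb R)$ is a group. It contains the hyperbolic part, in the real Jordan decomposition, of each of its elements.
- Orbits of real algebraic actions are embedded submanifolds and are open in their closures.
- A semialgebraic set has the same dimension as its Zariski closure.
- Every Zariski closed subgroup of a linear algebraic group is the stabilizer of a line in some rational representation (Chevalley).

### 2.1 All jets lie in one orbit

By the Noetherian property, the Zariski closure $G$ of $\Sigma(U)$ is constant for small $U$. Replace $M$ by a small ball about $p$ in a norm adapted to the derivative of $g$. Then:

- $\Sigma(U)$ is Zariski dense in $G$ for every neighbourhood $U\subset M$ of $p$;
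- $gM\subset M$, and $g^mx\to p$ for every $x\in M$.

If $s\in\Sigma(M)$, then $s\Sigma(U)\subset\Sigma(M)$ for small $U$, so $sG\subset G$. By Zariski density $GG\subset G$. Thus $G$ is a group.

Let $J^k$ be the manifold of $k$-jets of $d$-dimensional submanifolds of $\mathbb{RP}^n$. The group $G$ acts algebraically on it. For $0\le k\le r$, let $j^k:M\to J^k$ be the jet map, which is of class $C^{r-k}$. Put
$$z_k=j^k(p),\qquad O_k=Gz_k,\qquad H_k=\operatorname{Stab}_G(z_k).$$
Let $\mathfrak g$ and $\mathfrak h_k$ be the Lie algebras of $G$ and $H_k$. Note that $g\in H_r\subset\dots\subset H_0$.

**Lemma 1.** *For $0\le k\le r$ we have $j^k(M)\subset O_k$.*

*Proof.* For $s\in\Sigma(M)$ we have $j^k(sp)=sz_k$. By density and continuity, $j^k(M)\subset\overline{O_k}$. Since $O_k$ is open in its closure, $j^k(x)\in O_k$ for all $x$ near $p$. For arbitrary $x\in M$, apply this to $j^k(g^mx)=g^mj^k(x)$ with $m$ large. ∎

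### 2.2 The isotropy algebras are large

Write $\mathfrak g=\mathfrak g^-\oplus\mathfrak g^0\oplus\mathfrak g^+$, according as the eigenvalues of $\operatorname{Ad}g$ have modulus less than, equal to, or greater than $1$.

**Lemma 2.** *We have $\mathfrak g^+\subset\mathfrak h_r$. If $g$ is semisimple, then also $\mathfrak g^0\subset\mathfrak h_r$.*

*Proof.* Choose a rational representation $E$ of $G$ in which $H_r$ is the stabilizer of a line $\mathbb Rv$. We may assume that $Gv$ spans $E$. By Zariski density, $\Sigma(M)v$ spans $E$.

Let $\Pi\ne0$ be a limit point of $g^m/\|g^m\|$ in $\operatorname{End}(E)$. For $s\in\Sigma(M)$ we have
$$g^msz_r=j^r(g^msp)\longrightarrow z_r\quad\text{in }O_r\cong G/H_r .$$
Hence the lines $\mathbb Rg^msv$ converge to $\mathbb Rv$, and so $\Pi(sv)\in\mathbb Rv$. It follows that $\Pi(E)=\mathbb Rv$.

Suppose that $X\in\mathfrak g$ and that $X_m=\operatorname{Ad}(g^{-m})X$ is bounded for $m\ge0$. Divide the identity $Xg^m=g^mX_m$ by $\|g^m\|$ and pass to a subsequence. This gives $X\Pi=\Pi X_\infty$ for some $X_\infty\in\mathfrak g$. Thus $Xv\in\mathbb Rv$, that is, $X\in\mathfrak h_r$.

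The boundedness assumption holds on $\mathfrak g^+$. It also holds on $\mathfrak g^0$ when $g$ is semisimple. ∎

### 2.3 Brackets differentiate the normal component

Choose smooth local coordinates $(x,y)\in\mathbb R^d\times\mathbb R^{n-d}$, centred at $p$, in which $M$ is the graph of a function whose derivatives of order at most $r$ vanish at $0$. To obtain them, write $M$ as a graph and subtract the Taylor polynomial.

Regard $X\in\mathfrak g$ as a vector field $\xi_X\cdot\partial_x+\eta_X\cdot\partial_y$, and put
$$\nu_X(x)=\eta_X(x,0).$$
We use the bracket of vector fields, which agrees with the matrix bracket up to sign.

In the standard coordinates $(x,(y_\beta)_{|\beta|\le k})$ on $J^k$, the point $z_k$ is the origin. The time-$t$ flow of $X$ moves $\{y=0\}$ to the graph of $t\nu_X+O(t^2)$. So the tangent vector induced by $X$ at $z_k$ is
$$X\cdot z_k=\big(\xi_X(0),\,(\partial^\beta\nu_X(0))_{|\beta|\le k}\big).$$
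In particular,
$$\mathfrak h_k=\{X\in\mathfrak g:\ X(p)=0,\ \nu_X=O(|x|^{k+1})\}.\tag{1}$$

The tangent space to $j^{r-1}(M)$ at $z_{r-1}$ is $R=\mathbb R^d\times\{0\}$. By Lemma 1, $R\subset\mathfrak g\cdot z_{r-1}$. Define
$$\mathfrak q=\{Y\in\mathfrak g:\ Y\cdot z_{r-1}\in R\}=\{Y\in\mathfrak g:\ \nu_Y=O(|x|^r)\}.$$
Evaluation at $p$ therefore maps $\mathfrak q$ onto $T_pM$, with kernel $\mathfrak h_{r-1}$. The space $\mathfrak q$ is $\operatorname{Ad}g$-invariant, evaluation is equivariant, and $g$ contracts $T_pM$. Hence
$$\mathfrak q^-:=\mathfrak q\cap\mathfrak g^-\ \text{ maps onto }\ T_pM.\tag{2}$$

**Lemma 3.** *Let $Y\in\mathfrak q$, $X\in\mathfrak g$ and $1\le k\le r$. Suppose that $\nu_X=P+O(|x|^{k+1})$, where $P$ is a homogeneous polynomial map of degree $k$, possibly zero. If $k=r$, suppose also that $X(p)=0$. Then*
$$\nu_{[Y,X]}=\partial_{Y(p)}P+O(|x|^k).$$

*Proof.* Restricting $\eta_{[Y,X]}=Y\eta_X-X\eta_Y$ to $y=0$ gives
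$$\nu_{[Y,X]}=\xi_Y\cdot\partial_x\nu_X-\xi_X\cdot\partial_x\nu_Y+O(|\nu_X|+|\nu_Y|).$$
The first term is $\partial_{Y(p)}P+O(|x|^k)$, and the last is $O(|x|^k)$. The middle term is $O(|x|^{r-1})$, and it is $O(|x|^r)$ if $X(p)=0$. ∎

### 2.4 Stabilization

We claim that in each of the three cases
$$\mathfrak h_{r-1}=\mathfrak h_r.\tag{3}$$
Let $X\in\mathfrak h_{r-1}$. By (1), $X(p)=0$ and $\nu_X=P+O(|x|^{r+1})$ with $P$ homogeneous of degree $r$. We must show that $P=0$. Subtracting an element of $\mathfrak h_r$ from $X$ does not change $P$.

**Cases (a) and (b).** For $Y_1,\dots,Y_r\in\mathfrak q^-$, applying Lemma 3 $r$ times gives
$$\nu_{[Y_1,[Y_2,\dots,[Y_r,X]\dots]]}(0)=\partial_{Y_1(p)}\cdots\partial_{Y_r(p)}P .$$
By (2), it suffices to show that these iterated brackets vanish.

Decompose $\mathbb R^{n+1}=W_1\oplus\dots\oplus W_\ell$ according to the distinct moduli of the eigenvalues of $g$, in decreasing order. Elements of $\mathfrak g^0$ preserve each $W_i$. Elements of $\mathfrak g^-$ map $W_i$ into $\bigoplus_{j>i}W_j$. So a product of matrices from $\mathfrak g^-\oplus\mathfrak g^0$ vanishes if at least $\ell$ of its factors lie in $\mathfrak g^-$.

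In case (b), Lemma 2 lets us assume that $X\in\mathfrak g^-$. Each term of the expanded bracket then has $r+1\ge\ell$ factors in $\mathfrak g^-$, so it vanishes.

In case (a), if $\ell=n+1$ then $g$ is diagonalizable and case (b) applies. Otherwise $\ell\le n=r$. Lemma 2 lets us assume that $X\in\mathfrak g^-\oplus\mathfrak g^0$, and the $r$ factors $Y_i$ make every term vanish.

**Case (c).** Since $G$ is reductive, $\mathfrak g^0\oplus\mathfrak g^+$ is a parabolic subalgebra. By Lemma 2, $\mathfrak h_2$ contains a minimal parabolic subalgebra $\mathfrak b$. Thus $\mathfrak h_0$ is a parabolic subalgebra containing $\mathfrak b$.

By the standard description of such subalgebras, there is $Z\in\mathfrak b$, with $\operatorname{ad}Z$ diagonalizable over $\mathbb R$, whose negative, zero and positive eigenspaces satisfy
$$\mathfrak g=\mathfrak n^-\oplus\mathfrak l\oplus\mathfrak n^+,\qquad \mathfrak h_0=\mathfrak l\oplus\mathfrak n^+,\qquad\mathfrak n^+\subset\mathfrak b\subset\mathfrak h_2 .$$
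Since $Z\in\mathfrak h_2$, Lemma 3 with $k=r=2$ gives $[\mathfrak q,Z]\subset\mathfrak q$. Therefore $\mathfrak m=\mathfrak q\cap\mathfrak n^-$ maps onto $T_pM$. Evaluation at $p$ is injective on $\mathfrak n^-$, so
$$\mathfrak m=\{Y\in\mathfrak n^-:\ Y(p)\in T_pM\}.\tag{4}$$

We may assume that $X\in\mathfrak l$. Let $Y\in\mathfrak m$. Then $[Y,X]\in\mathfrak n^-$, and by Lemma 3,
$$\nu_{[Y,X]}=\partial_{Y(p)}P+O(|x|^2).$$
This vanishes at $0$, so $[Y,X](p)\in T_pM$. By (4), $[Y,X]\in\mathfrak q$, which forces $\partial_{Y(p)}P=0$. As $Y(p)\in T_pM$ is arbitrary, $P=0$. This proves (3).

### 2.5 Integration

By (3), the projection $\pi:O_r\to O_{r-1}$ is a local diffeomorphism. So the continuous map $j^r$ is locally a smooth function of $j^{r-1}$. If $M$ is $C^m$ with $m\ge r$, it follows that $j^r$ is $C^{m-r+1}$, and hence that $M$ is $C^{m+1}$. Thus $M$ is $C^\infty$.

An $r$-jet $z$ determines a $d$-plane $R(z)\subset T_{\pi z}J^{r-1}$, namely the tangent plane to the $(r-1)$-jet lift of any submanifold representing $z$. This assignment is equivariant, and $R(z_r)=R$ is tangent to $O_{r-1}$. Hence
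$$D_z=(d_z\pi)^{-1}R(z)$$
defines a $G$-invariant distribution of rank $d$ on $O_r$. The submanifold $j^r(M)$ is an integral manifold of $D$.

The pullback of $D$ to $G$ is the left-invariant distribution defined by $\mathfrak q$. It has an integral manifold through the identity, namely the preimage of $j^r(M)$. Therefore $\mathfrak q$ is a Lie subalgebra and $D$ is integrable.

The subalgebra $\mathfrak q^-$ consists of strictly triangular matrices, so $Q=\exp\mathfrak q^-$ is a unipotent algebraic group. By (2), $Qz_r$ is a $d$-dimensional integral manifold of $D$. By uniqueness in Frobenius' theorem, it agrees with $j^r(M)$ near $z_r$. Consequently
$$\Sigma(U)\subset QH_r\qquad\text{for small }U.$$

The set $QH_r$ is semialgebraic of dimension $d+\dim H_r$, and $\Sigma(U)$ is Zariski dense in $G$. Hence
$$\dim Gp\le\dim G-\dim H_r\le d.$$
By Lemma 1, $M\subset Gp$. So $M$ is open in $Gp$. ∎

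### 2.6 Minimal sets

We apply Theorem D through the following lemma.

**Lemma 4.** *Let $\Lambda\subset\mathbb{RP}^n$ be compact, with $S\Lambda\subset\Lambda$ and every $S$-orbit in $\Lambda$ dense. Let $M$ be a relatively open subset of $\Lambda$ which is a $C^1$ submanifold, and let $p\in M$. Then $\Sigma(U)=\{s\in S:sp\in U\}$, so $\Sigma(M)p$ is dense in $M$. If the second hypothesis of Theorem D holds as well, then $G$ has finite index in the Zariski closure of $S$.*

*Proof.* If $sp\in M$, then $s$ maps a neighbourhood of $p$ in $M$ into $M$. By the inverse function theorem, $s(M,p)=(M,sp)$.

By minimality and compactness, finitely many sets $s_i^{-1}U$ with $s_i\in S$ cover $\Lambda$. So for each $s\in S$, some $s_is$ lies in $\Sigma(U)$. Hence $S\subset\bigcup_i s_i^{-1}G$. ∎

## 3. Proof of Theorem B

We regard affine maps of $\mathbb R^n$ as elements of $\mathrm{GL}_{n+1}(\mathbb R)$.

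**Lemma 5.** *In suitable affine coordinates, a $d$-dimensional model $V$ is the graph of a polynomial map $\mathbb R^d\to\mathbb R^{n-d}$. If $d\ge1$, then $V$ contains a moment curve.*

*Proof.* The orbit $V$ is an analytic submanifold. Choose coordinates centred at $p$ in which
$$a=\operatorname{diag}(\lambda_1,\dots,\lambda_n),\qquad T_pV=\mathbb R^d\times\{0\}.$$
Near $p$, the set $V$ is given by analytic equations $x_j=P_j(x_1,\dots,x_d)$, $j>d$. By invariance under $a$, a monomial $x^\beta$ can occur in $P_j$ only if $\lambda_1^{\beta_1}\cdots\lambda_d^{\beta_d}=\lambda_j$. There are finitely many such $\beta$, so $P_j$ is a polynomial.

The full graph of $(P_j)$ and the set $V$ are both invariant under $a^{\pm1}$, and they agree near $p$. Hence they are equal.

If $d\ge1$, choose $Y$ in the Lie algebra of $\mathcal U$ with $Yp\ne0$, where $p$ is viewed in $\mathbb R^{n+1}$. Since $Y$ is nilpotent, the nonzero vectors among $Yp,Y^2p,\dots$ are linearly independent. Thus $t\mapsto\exp(tY)p$ is a moment curve. ∎

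**Part 1.** Let $S$ be the semigroup generated by the $f_i$, and let $\bar S$ be its Zariski closure. Let $p$ be the fixed point of $f_1$, and let $a\in\bar S$ be the hyperbolic part of $f_1$. Its linear part is diagonalizable with eigenvalues in $(0,1)$, and $p$ is its only fixed point in $\mathbb R^n$.

By Mostow's theorem [Mo], $\bar S=\mathcal U\rtimes L$, where $\mathcal U$ is the unipotent radical, $L$ acts completely reducibly, and $L$ can be chosen to contain any given completely reducible subgroup. We choose $L$ to contain $a$.

The invariant hyperplane $\mathbb R^n\times\{0\}$ has an $L$-invariant complement. So $L$ fixes a point of affine space, which must be $p$. Hence $V=\bar Sp=\mathcal Up$ is a model.

By Lemma 5, $V$ is a closed algebraic set. The orbit $Sp$ is dense in $K$ and Zariski dense in $V$. Thus $V$ is the Zariski closure of $K$.

Conversely, let $V=\mathcal Up$ be a model, and let $B$ be a compact neighbourhood of $p$ in $V$. Choose a compact set $C\subset\mathcal U$ with $B\subset Cp$. For large $m$, all maps $ua^m$ with $u\in C$ are contractions. The open subsets $ua^m(\operatorname{int}B)$ of $V$ cover $B$. The maps in a finite subcover have an attractor that contains $B$ and lies in $V$.

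**Part 2.** An algebraic set containing a nontrivial self-affine set contains its Zariski closure, which is a model of positive dimension. By Lemma 5 it contains a moment curve.

Conversely, the substitutions $t\mapsto t+b$ and $t\mapsto t/2$ show that every moment curve is a model. By part 1 it contains a nontrivial self-affine set.

**Part 3.** We prove the following claim.

*If $F\in C^\infty(\mathbb R^n)$ and $A=\{F=0\}$, then $F|_V$ vanishes to infinite order at $\mu$-almost every point of $A$.*

Applied to local defining functions of $N$, the claim gives a point $x\in N\cap V$ with $T_xV\subset T_xN$. In the analytic case it also gives $V\subset N$ near $x$.

The measure $\mu$ is the image of a Bernoulli measure under the coding map. By martingale convergence, $\mu$-almost every $x\in A$ has an address $i_1i_2\dots$ such that the maps $g_m=f_{i_1}\circ\dots\circ f_{i_m}$ satisfy
$$\mu(g_m^{-1}A)\to1.\tag{5}$$
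Fix such an $x$, and a graph parametrization $\gamma$ of $V$ with $\gamma(0)=x$. Suppose that some derivative of $F\circ\gamma$ of order $k$ is nonzero at $0$.

Choose $\sigma,\tau\in(0,1)$ with $\|Df_i\|\le\tau$ and $\|Df_i^{-1}\|\le\sigma^{-1}$ for all $i$. Choose an integer $b\ge k$ with $\tau^{b+1}<\sigma^k$. Let $P$ be the Taylor polynomial of $F$ at $x$ of degree $b$, and put $P_m=(P\circ g_m)|_V$.

The $P_m$ lie in the finite-dimensional space of restrictions to $V$ of polynomials of degree at most $b$. Fix a norm on this space. We have $P\circ\gamma=P_m\circ g_m^{-1}\circ\gamma$ and $g_m^{-1}x\in K$. Differentiating $k$ times at $0$ gives
$$\|P_m\|\ge c\,\sigma^{mk},$$
with $c>0$ independent of $m$. On the other hand, Taylor's theorem gives
$$|P_m|\le C\tau^{m(b+1)}\quad\text{on }K\cap g_m^{-1}A.$$

By (5), $P_m/\|P_m\|\to0$ in $\mu$-measure. A subsequential limit is therefore a polynomial that vanishes on $\operatorname{supp}\mu=K$ but not identically on $V$. This contradicts the definition of $V$. ∎

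**Remark.** No fixed finite order of smoothness suffices in part 3. Given $r\geq1$, take $0<\theta<3^{-r}$ and
$$K=\Big\{\sum_{k\ge1}\epsilon_k(3^{-k},\theta^k):\ \epsilon_k\in\{0,1\}\Big\}.$$
This is the graph of a function on a Cantor set with Hölder exponent greater than $r$. By Whitney's extension theorem it lies on a $C^r$ curve. Its Zariski closure is invariant under $\operatorname{diag}(1/3,\theta)$ and under translation by $(1/3,\theta)$, so it is $\mathbb R^2$. By part 3, $K$ lies on no analytic curve. This gives a negative answer to the question in [FK] of whether a self-affine subset of a $C^2$ plane curve must lie on an analytic curve.

## 4. Proof of Theorem A(1), and low-dimensional models

Let $M\subset K$ be the given submanifold, and let $S$ be the semigroup generated by the $f_i$. Every $S$-orbit in $K$ is dense. Choose $g\in S$ with $g(K)\subset M$, and let $p\in M$ be its fixed point.

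Lemma 4 and Theorem D(a) give $\dim\bar Sp=d$. By the proof of Theorem B(1), the Zariski closure $V$ of $K$ is a model and a single $\bar S$-orbit. So $\dim V=d$, and $M$ is open in $V$. The set $\bigcup_{s\in S}sM$ is then open in $V$ and dense in $K$. ∎

**Curves.** By Lemma 5, a one-dimensional model is connected and contains a moment curve as an open and closed subset. So it is a moment curve.

**Surfaces in $\mathbb R^3$.** By the proof of Lemma 5, a two-dimensional model has an equation $z=P(x,y)$, where $P$ has no constant or linear terms and $P(\lambda_1x,\lambda_2y)=\lambda_3P(x,y)$. We may assume $\lambda_1\ge\lambda_2$.

By affine homogeneity, the Hessian of $P$ has constant rank. If the rank is zero, then $P=0$. If it is positive and $\lambda_1=\lambda_2$, then $P$ is a quadratic form. Otherwise the quadratic part of $P$ is a single monomial, and after scaling there are three cases.

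- The quadratic part is $x^2$. Then $P=x^2$.
- $P=y^2+bx^ky+cx^m$ with $k\ge2$ and $m\ge3$. The Hessian determinant must vanish identically, which gives $b=c=0$.
- $P=xy+cx^k$ with $k\ge3$. Suppose $c\ne0$. The $x$-axis meets the surface at the origin with multiplicity $k$. At a point with $x\ne0$, every line not contained in the surface meets it with multiplicity at most $3$. Homogeneity forces $k=3$.

This leaves the five surfaces listed in the introduction, and each is a model. For the first four, translations of $(x,y)$ lift to unipotent affine symmetries. For the fifth, the maps $(x,y)\mapsto(x+s,\,y-3sx+t)$ do.

## 5. Limit sets

We recall the following facts [B1, BQ]. An element of $\mathsf G$ is *loxodromic* if its hyperbolic part is conjugate into the interior of a Weyl chamber. Such an element is semisimple. It has an attracting fixed point in $\mathsf G/\mathsf P$, at which its derivative has spectral radius less than $1$. A Zariski dense subgroup $\Gamma$ contains loxodromic elements. The closure of their attracting points is the limit set $\Lambda$, and $\Gamma$ acts minimally on it.

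**Proof of Theorem C.** Let $M\subset\Lambda$ be the given submanifold. If $\dim M=0$, minimality and compactness make $\Lambda$ finite. Zariski density then forces $\mathsf G/\mathsf P$ to be a point. So assume $\dim M\ge1$.

Embed $\mathsf G/\mathsf P$ equivariantly in a projective space, using the line $\wedge^{\dim\mathsf P}\operatorname{Lie}(\mathsf P)$ in $\wedge^{\dim\mathsf P}\operatorname{Lie}(\mathsf G)$. Let $S$ be the image of $\Gamma$ in this representation. Its Zariski closure is semisimple and contains the image of $\mathsf G$ with finite index.

Choose a loxodromic element of $\Gamma$ with attracting point $p\in M$. By Lemma 4, the hypotheses of Theorem D hold and $G$ has finite index in the Zariski closure of $S$. In particular $G$ is reductive. Theorem D(c) gives $\dim M=\dim\mathsf G/\mathsf P$.

Thus $\Lambda$ has nonempty interior, and by minimality it is open. It is also closed, and $\mathsf G/\mathsf P$ is connected. ∎

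**Proof of the Corollary.** We use these standard properties of a projective Anosov representation $\rho$ [GW].

- The image is discrete and the kernel is finite.
- The limit set $\Lambda$ is equivariantly homeomorphic to the boundary of the hyperbolic group $\Gamma$. Since $\Lambda$ is infinite here, $\Gamma$ acts minimally on it and cocompactly on its distinct triples.
- Each element of infinite order is proximal, has its attracting point in $\Lambda$, and fixes exactly two points of $\Lambda$.

Since $\rho$ is irreducible, $\mathsf G$ is semisimple without compact factors [BCLS, Lemma 2.19]. Moreover, $\rho$ remains irreducible on subgroups of finite index [GW, Lemma 5.12]. We may therefore assume $\rho(\Gamma)\subset\mathsf G$, and we work with lifts to $\mathrm{SL}_{n+1}(\mathbb R)$.

Choose a loxodromic $g\in\rho(\Gamma)$, with attracting point $p\in\Lambda$. By Lemma 4 and Theorem D(c), a neighbourhood of $p$ in $\Lambda$ is open in $\mathsf Gp$. By minimality, all of $\Lambda$ is an open subset of $\mathsf Gp$. Since $\Lambda$ is compact and $\mathsf Gp$ is connected, $\Lambda=\mathsf Gp$.

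Let $\mathfrak a$ be the maximal split abelian subalgebra determined by $g$, and let $W$ be the restricted Weyl group. The line $p$ is the highest restricted weight space; call its weight $\chi$. The weight lines corresponding to $W\chi$ lie in $\mathsf Gp=\Lambda$ and are fixed by $g$. Hence $|W\chi|\le2$.

All restricted weights lie in the convex hull of $W\chi$, and they span $\mathfrak a^*$. Also, the elements of $W\chi$ sum to zero. It follows that $\dim\mathfrak a=1$. So $\mathsf G$ is simple of rank one, and the orbit $\Lambda$ of the highest weight line is the boundary of its symmetric space.

The group $\mathsf G$ acts properly on distinct triples of this boundary, and its discrete subgroup $\rho(\Gamma)$ acts cocompactly on them. Therefore $\rho(\Gamma)$ is cocompact in $\mathsf G$. ∎

## 6. Sharpness

Fix $1\le d\le n-1$ and put $c=n-d$. Use coordinates $(x_1,\dots,x_c,y_1,\dots,y_{d-1},z)$ on $\mathbb R^n$. For continuous $\Phi:[0,1]\to\mathbb R$, let
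$$M_\Phi=\Big\{\Big(t,t^2,\dots,t^c,\ y,\ \Phi(t)+\sum_{j=1}^{d-1}y_jt^j\Big):\ t\in[0,1],\ y\in\mathbb R^{d-1}\Big\}.$$
On $M_\Phi$, every polynomial in $t$ of degree at most $c$ is an affine function of $x$. Call an affine map *triangular* if its linear part is lower triangular in the order $x_1,\dots,x_c,y_{d-1},\dots,y_1,z$. We construct two kinds of triangular maps sending $M_\Phi$ into itself.

**Shears.** For $e\in\mathbb R^{d-1}$, put $e_d=0$ and define $T_e$ by
$$x'=x,\qquad y_j'=y_j+e_j-e_{j+1}x_1,\qquad z'=z+e_1x_1 .$$
These maps are triangular and unipotent. They preserve $M_\Phi$ because $\sum_j(e_j-e_{j+1}t)t^j=e_1t$. They act transitively on each fibre $\{t=\text{const}\}$.

**Lifts.** Let $\varphi(t)=\lambda t+b$ map $[0,1]$ into itself, with $0<\lambda<1$. Suppose that
$$\Phi\circ\varphi=\kappa\Phi+R,\qquad 0<|\kappa|<\lambda^{n-1},\tag{6}$$
where $R$ is a polynomial of degree at most $n-1$. Since $n-1=c+d-1$, we can write
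$$R=h_0-\sum_{j=1}^{d-1}h_j\varphi^j$$
with polynomials $h_j$ of degree at most $c$. Here $\varphi^j$ denotes a power, not an iterate. Define linear forms $L_j(y)$ by
$$\kappa\sum_{j=1}^{d-1}y_jt^j=\sum_{j=0}^{d-1}L_j(y)\varphi(t)^j .$$
The formulas
$$x_i'=\varphi(t)^i,\qquad y_j'=L_j(y)+h_j(t),\qquad z'=\kappa z+h_0(t)-L_0(y)$$
define an affine map $F$ of $\mathbb R^n$, once each $t^i$ is replaced by $x_i$.

Substitution shows that $F$ maps $M_\Phi$ onto the part of $M_\Phi$ lying over $\varphi([0,1])$. The map $F$ is triangular, with diagonal entries $\lambda^i$, $\kappa\lambda^{-j}$ and $\kappa$. All of these have modulus in $(0,1)$.

**Proof of Theorem A(2).** Put $\theta_0=2^{-\alpha}$, $\theta_1=1-\theta_0$, and $\varphi_i(t)=(t+i)/2$ for $i=0,1$. Let $\psi$ be the distribution function of the binary Bernoulli measure with weights $\theta_0,\theta_1$, so that
$$\psi\circ\varphi_0=\theta_0\psi,\qquad\psi\circ\varphi_1=\theta_0+\theta_1\psi .$$
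This classical function is strictly increasing and singular [Sa]. Its increments on dyadic intervals of length $2^{-k}$ are at most $2^{-\alpha k}$, so it is $\alpha$-Hölder.

Let $\Phi$ be an $(n-1)$-fold primitive of $\psi$. Then $\Phi$ is $C^{n-1,\alpha}$ and nowhere analytic. It satisfies (6) for $\varphi_i$, with $\kappa=2^{-(n-1)}\theta_i$. Let $F_0,F_1$ be the corresponding lifts.

Let $B=M_\Phi\cap\{|y|\le1\}$. In the part of $M_\Phi$ over $\varphi_i([0,1])$, the set $F_i(B)$ contains a relatively open subset meeting every fibre. By compactness, finitely many sets $T_eF_i(B)$ cover $B$.

These finitely many maps $T_eF_i$ are triangular, with diagonal entries of modulus less than $1$. A diagonal change of coordinates makes them all Euclidean contractions. Their attractor $K$ satisfies
$$B\subset K\subset M_\Phi .$$
So $K$ is a $d$-dimensional $C^{n-1,\alpha}$ submanifold near each point with $0<t<1$ and $|y|<1$. For $d=1$ it is the whole arc $M_\Phi$.

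If $K$ lay in a $d$-dimensional algebraic set, its Zariski closure would be a $d$-dimensional analytic manifold by Theorem B(1). Then $\Phi$ would be analytic on $(0,1)$, a contradiction. ∎

**Sharpness in Theorem D.** Let $E\subset[0,1]$ be a Cantor set of positive measure containing $0$ and $1$. Let $\varphi_1,\varphi_2,\dots$ be the increasing affine maps from $(0,1)$ onto its complementary intervals, with slopes $\lambda_i$.

As $w$ ranges over finite words, including the empty word, the sets $\varphi_w(E\cap(0,1))$ are pairwise disjoint. Define $\omega=(-1)^{|w|}$ on the set indexed by $w$, and $\omega=0$ elsewhere. Then $\omega\circ\varphi_i=-\omega$ on $(0,1)$.

An $n$-fold primitive $\Phi$ of $\omega$ is $C^{n-1,1}$. It satisfies (6) for $\varphi_i$, with $\kappa=-\lambda_i^n$.

Let $S$ be generated by the lifts $F_i$ and all the shears. Let $M$ be the part of $M_\Phi$ over $(0,1)$, and let $p\in M$ be the fixed point of $g=F_1$. Every element of $S$ maps $M$ onto an open subset of $M$. Every subinterval of $(0,1)$ contains some $\varphi_w((0,1))$, so $Sp$ is dense in $M$. Thus both hypotheses of Theorem D hold.

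In every subinterval, $\omega$ takes each of the values $\pm1$ on a set of positive measure, and it takes no values other than $0,\pm1$. So $\Phi$ is not $C^n$ on any interval. Hence no open subset of $M$ is open in an orbit of a Lie group of projective transformations. ∎

## References

[BK] C. Bandt, A. Kravchenko, *Differentiability of fractal curves*, Nonlinearity 24 (2011), 2717–2728.

[B1] Y. Benoist, *Propriétés asymptotiques des groupes linéaires*, Geom. Funct. Anal. 7 (1997).

[B2] Y. Benoist, *Convexes divisibles I*, in Algebraic Groups and Arithmetic, Tata Inst. Fund. Res., 2004.

[BFL] Y. Benoist, P. Foulon, F. Labourie, *Flots d'Anosov à distributions stable et instable différentiables*, J. Amer. Math. Soc. 5 (1992).

[BQ] Y. Benoist, J.-F. Quint, *Random Walks on Reductive Groups*, Springer, 2016.

[BCR] J. Bochnak, M. Coste, M.-F. Roy, *Real Algebraic Geometry*, Springer, 1998.

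[Bo] A. Borel, *Linear Algebraic Groups*, 2nd ed., Springer, 1991.

[BCLS] M. Bridgeman, R. Canary, F. Labourie, A. Sambarino, *The pressure metric for Anosov representations*, Geom. Funct. Anal. 25 (2015).

[COZ] R. Canary, H. Oh, A. Zimmer, *Bi-Lipschitz rigidity of discrete subgroups*, arXiv:2405.00249.

[ELO] S. Edwards, M. Lee, H. Oh, *Anosov groups: local mixing, counting and equidistribution*, Geom. Topol. 27 (2023).

[FK] D.-J. Feng, A. Käenmäki, *Self-affine sets in analytic curves and algebraic surfaces*, Ann. Acad. Sci. Fenn. Math. 43 (2018); arXiv:1612.07136.

[Gr] M. Gromov, *Rigid transformations groups*, in Géométrie différentielle (Paris, 1986), Hermann, 1988.

[GW] O. Guichard, A. Wienhard, *Anosov representations: domains of discontinuity and applications*, Invent. Math. 190 (2012), 357–438.

[La] F. Labourie, *Anosov flows, surface groups and curves in projective space*, Invent. Math. 165 (2006).

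[Ma] P. Mattila, *On the structure of self-similar fractals*, Ann. Acad. Sci. Fenn. Ser. A I Math. 7 (1982), 189–195.

[Mo] G. D. Mostow, *Fully reducible subgroups of algebraic groups*, Amer. J. Math. 78 (1956).

[PS] R. Potrie, A. Sambarino, *Eigenvalues and entropy of a Hitchin representation*, Invent. Math. 209 (2017).

[Sa] R. Salem, *On some singular monotonic functions which are strictly increasing*, Trans. Amer. Math. Soc. 53 (1943).

[Si] I. M. Singer, *Infinitesimally homogeneous spaces*, Comm. Pure Appl. Math. 13 (1960).

[ZZ] T. Zhang, A. Zimmer, *Regularity of limit sets of Anosov representations*, arXiv:1903.11021.

[Z] A. Zimmer, *Projective Anosov representations, convex cocompact actions, and rigidity*, arXiv:1704.08582.
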